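\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{sep}

\begin{document}

\title[Full metric differentiation]{Full metric differentiation on
differentiability spaces, and a characterization of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hilbert space valued Lipschitz maps on an arbitrary
differentiability space are differentiable almost everywhere. This solves a
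problem of Caama\~no, Eriksson-Bique and Soultanis. For targets that embed in
Hilbert space, it extends the metric differentiation theorem of Cheeger,
Kleiner and Schioppa from distinguished geodesics to all pairs of points. We
also prove the converse: both statements fail for every Banach space that is
not isomorphic to a Hilbert space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Lipschitz maps defined on differentiability spaces, that
is, on metric measure spaces which satisfy the conclusion of Cheeger's theorem
\cite{Che}. We strengthen the metric differentiation theorem of \cite{CKS} for
targets that embed in Hilbert space, with no further assumption on the domain.
We then show that no other Banach space can serve as the target of such a
theorem, and more generally no other complete metric space with enough
dilations.

We first recall what is known and state the results. Comments on the proofs,
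and on the origin of the ideas they use, close the introduction.

\subsection*{Metric differentiation along lines and for all pairs}
Let $(X,d,\mu)$ be a differentiability space, $(U,\phi)$ a chart of dimension
$n$, and $F:X\to Z$ a Lipschitz map to a metric space. Cheeger, Kleiner and
Schioppa \cite{CKS} attach to almost every $x\in U$ a seminorm $\|\cdot\|_F$ on
$T_xX=\R^n$. They prove that every blow-up of $X$ at $x$ is swept out by
geodesic lines on which the chart is affine, and that $\|\cdot\|_F$ computes the
blow-up of the pullback distance between two points \emph{on one such line}.
Kirchheim's theorem \cite{Kir} for $X=\R^n$ says more, since it controls all
pairs of points.

\begin{definition}\label{def:full}
The map $F$ is \emph{fully metrically differentiable} at $x\in U$ if there is a
seminorm $\|\cdot\|$ on $\R^n$ such that, as $y,z\to x$,
\begin{equation}\label{eq:full}
 d_Z(F(y),F(z))=\|\phi(y)-\phi(z)\|+o\bigl(d(x,y)+d(x,z)\bigr).
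\end{equation}
If $Z$ is a Banach space, $F$ is \emph{differentiable} at $x$ if there is a
linear map $A:\R^n\to Z$ with $F(y)-F(x)=A(\phi(y)-\phi(x))+o(d(x,y))$.
\end{definition}

Differentiability implies \eqref{eq:full}. Some restriction on the target is
needed for \eqref{eq:full}: it fails for the identity map of the Heisenberg
group, and if it holds almost everywhere for all targets then $X$ is
rectifiable \cite{CDJPS}.

When $X$ is doubling and satisfies a Poincar\'e inequality, Lipschitz maps into
Banach spaces with the Radon--Nikodym property are differentiable almost
everywhere \cite{CK}. This property in turn forces $X$ to be covered, up to a
null set, by countably many subsets of such spaces \cite{BL,EB}. Schioppa
\cite{Sch2} found a differentiability space that does not have it. Bate and
Wald \cite{BW} then constructed differentiability spaces on which
differentiation fails for maps into $\ell_q$, for any given $q>2$, and into
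every non-superreflexive space. These spaces still differentiate maps into
every $2$-uniformly convex space, such as $\ell_p$ with $1<p\le2$. To our
knowledge, no infinite dimensional target was known to work on all
differentiability spaces.

\subsection*{Hilbert space targets}
Caama\~no, Eriksson-Bique and Soultanis \cite{CES} recently proved that a
differentiability space which embeds in a Banach space with the Radon--Nikodym
property is rectifiable, by an argument that avoids differentiating the
embedding. At the end of their introduction they ask whether every
differentiability space differentiates $\ell_2$-valued maps. The answer is yes.

\begin{theorem}\label{thm:hilbert}
Every Lipschitz map from a differentiability space to a Hilbert space is
differentiable almost everywhere.
\end{theorem}

This removes the restriction to lines from the theorem of \cite{CKS}.

\begin{theorem}\label{thm:metric}
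Let $X$ be a differentiability space, and let $Z$ be a metric space that admits
a bilipschitz embedding in a Hilbert space. Then every Lipschitz map $F:X\to Z$
satisfies \eqref{eq:full} almost everywhere, with the seminorm $\|\cdot\|_F$.
\end{theorem}

\subsection*{The converse}
We say that a metric space $Z$ \emph{has dilations} if there is a point
$o\in Z$ such that, for all $z\in Z$ and $r\in(0,1)$, some map $Z\to Z$
multiplies distances by $r$ and sends $o$ to $z$. Banach spaces and Carnot
groups have dilations.

\begin{theorem}\label{thm:converse}
Let $Z$ be a complete metric space which has dilations and admits no
bilipschitz embedding in a Hilbert space. Then there are a compact
differentiability space $X$, with a doubling measure and a single chart of
dimension $3$, and a Lipschitz map $F:X\to Z$ that is fully metrically
differentiable at almost no point.
\end{theorem}

In these examples \eqref{eq:full} already fails for $z=x$. Together, the three
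theorems settle the case of Banach targets.

\begin{corollary}\label{cor:banach}
For a real Banach space $Y$ the following are equivalent.
\begin{enumerate}
\item Every Lipschitz map from a differentiability space to $Y$ is
differentiable almost everywhere.
\item Every Lipschitz map from a differentiability space to $Y$ is fully
metrically differentiable almost everywhere.
\item $Y$ is isomorphic to a Hilbert space.
\end{enumerate}
\end{corollary}

In particular, $\ell_p$ and $L_p[0,1]$ have these properties only for $p=2$.
A curvature bound on the target is no substitute for the embedding either. This
contrasts with the rigidity found in \cite[Section~9]{CKS} for maps from inverse
limits of graphs.

\begin{theorem}\label{thm:alexandrov}
The conclusion of Theorem~\ref{thm:converse} also holds for some compact
$\R$-tree $Z$, and for some compact, infinite dimensional Alexandrov space $Z$
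of nonnegative curvature.
\end{theorem}

We do not characterize the admissible targets among metric spaces without
dilations.

\subsection*{Further discussion}
To prove Theorem~\ref{thm:hilbert} we compose the given map with a Gaussian
random functional. Where the map is not differentiable, the resulting scalar
function has unbounded difference quotients. We smooth it at the scale where
the \emph{expected} supremum of these quotients reaches a large level
$\Lambda$. This scale is not random, so the smoothed function has a gradient of
size $O(1)$ on average. By Gaussian concentration, its largest difference
quotient is nevertheless comparable to $\Lambda$ on a set of definite measure.
A differentiability space cannot carry such functions for all $\Lambda$. This
last step, Lemma~\ref{lem:flat}, is a variant of the constructions of
nondifferentiable functions by Bate \cite{Bat} and Schioppa \cite{Sch1}.

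The spaces in Theorem~\ref{thm:converse} consist of copies of $[0,1]^3$, indexed
by a Cantor set and joined in the manner of Laakso \cite{Laa}. The use of
shortcuts comes from \cite{LLRa,Sch2,BW}. The idea that capacity in dimension
three and orthogonality across scales make Lipschitz functions collapse
shortcuts is due to Schioppa \cite{Sch2}. Periodic strips, used to compare many
sheets two at a time without losing the doubling property, appear in the
solution of the Lang--Plaut problem \cite{OAI}. What we add is to copy the
lengths of the shortcuts from a finite subset of $Z$, and to take their
frequencies from the dual description of its Euclidean distortion \cite{LLR}.
Then a map to $Z$ can keep all shortcuts open, while a real-valued function has
to collapse most of them.

\section{Preliminaries}

\subsection{Conventions}
Metric measure spaces $(X,d,\mu)$ are complete and separable, $\mu$ is a Radon
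measure, and balls are open. A \emph{chart} is a Borel set $U$ with a Lipschitz
map $\phi:X\to\R^n$ such that every Lipschitz function $X\to\R$ is
differentiable, with a unique differential, at almost every $x\in U$.
A \emph{differentiability space} is covered, up to a null set, by countably many
charts. Overlapping charts are differentiable with respect to each other almost
everywhere, so the notions in Definition~\ref{def:full} depend on the chart
only on a null set.

For a function $u$, we write $\Lip u(x)$ and $\lip u(x)$ for the upper and
lower limits of $r^{-1}\sup_{B(x,r)}|u-u(x)|$ as $r\to0$. Uniqueness of
differentials at $x$ means that $\lambda\mapsto\Lip(\lambda\circ\phi)(x)$ is a
norm on $(\R^n)^*$.

\subsection{Known results on differentiability spaces}
We use the following facts about a differentiability space $X$.
\begin{description}
\item[(D1)] If $A\subset X$ is closed, then for almost every $x\in A$ we have
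$\dist(y,A)=o(d(x,y))$ as $y\to x$. This is the statement that porous sets are
null \cite{BS}.
\item[(D2)] Up to a null set, $X$ is a countable union of compact sets that are
doubling as metric spaces \cite[Lemma~8.3]{Bat}, \cite[Section~2.4]{CKS}.
\item[(D3)] If $A\subset X$ is closed and $u:A\to\R$ is Lipschitz, then
$\Lip u=\lip u$ almost everywhere on $A$. For $A=X$ see \cite{Sch1} or
\cite[Section~6.2]{CKS}. The general case follows by extending $u$, since by
(D1) this changes neither quantity at almost every point of $A$.
\item[(D4)] Let $F:X\to Z$ be Lipschitz, put $\varrho(y,z)=d_Z(F(y),F(z))$, and
let $(U,\phi)$ be a chart. For almost every $x\in U$, every sequence
$r_j\searrow0$ has a subsequence along which
$(r_j^{-1}X,\,x,\,(\phi-\phi(x))/r_j,\,\varrho/r_j)$ converges in the pointed
Gromov--Hausdorff sense to some $(\hat X,\hat x,\hat\phi,\hat\varrho)$ with
$\hat X$ proper. Moreover, for all $y\in\hat X$ and $v\in\R^n$ there is
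$\gamma:\R\to\hat X$ with
\[
 \gamma(0)=y,\qquad \hat\phi(\gamma(t))=\hat\phi(y)+tv,\qquad
 \hat\varrho(\gamma(s),\gamma(t))=\|v\|_F\,|s-t| .
\]
\end{description}
Statement (D4) is the metric differentiation theorem of
\cite[Sections~7 and~8.3]{CKS}. It is shown there that the blown-up measure,
which is doubling, is an integral of length measures on such geodesic lines.
These lines therefore pass through a dense set of points, and by the
Arzel\`a--Ascoli theorem through every point.

\subsection{Gaussian processes}\label{subsec:gauss}
Let $K$ be a compact doubling metric space, $H$ a real Hilbert space, and
$g:K\to H$ a $1$-Lipschitz map. Let $(u(x))_{x\in K}$ be the centered Gaussian
process with covariance $\E\,u(x)u(y)=\langle g(x),g(y)\rangle$, so that
$\E|u(x)-u(y)|^2\le d(x,y)^2$. For any function $f:K\to\R$ put
\[
 Sf(x)=\sup_{y\in K\setminus\{x\}}\frac{|f(y)-f(x)|}{d(x,y)} .
\]
We need three classical facts.
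\begin{description}
\item[(G1)] The process $u$ has a version with continuous paths, and
$\E\sup_{B(x,r)}|u-u(x)|\le Cr$, where $C$ depends only on the doubling
constant. This is Dudley's entropy bound \cite[Chapter~11]{LT}.
\item[(G2)] The supremum of a continuous centered Gaussian process on a compact
metric space, all of whose variances are at most $1$, has variance at most $1$
\cite[Theorem~5.8]{BLM}.
\item[(G3)] If $\E\,Su(x)<\infty$, then
$\{(g(y)-g(x))/d(x,y):y\in K\setminus\{x\}\}$ is precompact in $H$. This
follows from Sudakov's minoration \cite[Section~3.3]{LT}.
\end{description}

\section{Differentiation of maps into Hilbert space}

In this section we prove Theorems~\ref{thm:hilbert} and~\ref{thm:metric}.
Throughout, $K$ is a compact doubling subset of positive measure in a
differentiability space, and $K$ is the support of $\mu|_K$. Balls and
pointwise Lipschitz constants are taken in $K$, and constants $C$ depend only
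on $(K,\mu|_K)$. The main step is the following.

\begin{theorem}\label{thm:width}
Let $g:K\to H$ be $1$-Lipschitz, and let $u$ be the process of
Subsection~\ref{subsec:gauss}. Then $\E\,Su(x)<\infty$ for almost every
$x\in K$.
\end{theorem}

\subsection{Functions with small gradient}

\begin{lemma}\label{lem:flat}
Let $f_j:K\to\R$ be $1$-Lipschitz. If $\|f_j\|_\infty\to0$ and $\Lip f_j\to0$
in measure, then $Sf_j\to0$ in measure.
\end{lemma}

\begin{proof}
Otherwise we may assume that $\mu\{Sf_j>\delta\}>\delta$ for all $j$, where
$0<\delta<1$. Put $\eps_j=2^{-j-2}\delta$ and $s_0=\diam K$. Passing to a
subsequence, we choose inductively first $f_j$, and then a number
$0<s_j<s_{j-1}/2$ and a compact set $A_j\subset K$, so that
\begin{gather*}
 2\|f_j\|_\infty\le\eps_js_{j-1},\qquad
 \mu(K\setminus A_j)\le2^{-j-1}\delta,\\
 |f_j(y)-f_j(x)|\le\eps_j\,d(x,y)\quad\text{if $x\in A_j$ and $d(x,y)\le s_j$.}
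\end{gather*}
Let $f=\sum_{j\ge1}f_j$ and $A=\bigcap_jA_j$, so that
$\mu(K\setminus A)\le\delta/2$.

Let $x\in A$ and $y\in K$ with $s_k<d(x,y)\le s_{k-1}$. Use the Lipschitz bound
on $A_j$ for $j<k$ and the uniform bound for $j>k$. This gives
\begin{equation}\label{eq:oneterm}
 \sum_{j\ne k}|f_j(y)-f_j(x)|\le\tfrac{\delta}{4}\,d(x,y).
\end{equation}
In particular $|f(y)-f(x)|\le2d(x,y)$ for all $x\in A$ and $y\in K$. In the same
way, $|f(y)-f(x)|\le\delta s_k/4$ if $x\in A$ and $d(x,y)\le s_k$. Thus $f|_A$
is Lipschitz and $\lip(f|_A)\le\delta/4$ on $A$.

The set where $Sf_k>\delta$ for infinitely many $k$ has measure at least
$\delta$, so it meets $A$ in a set of positive measure. Let $x$ be a point of
the intersection at which (D1) holds for $A$. For infinitely many $k$ there is
$y_k\in K$ with $|f_k(y_k)-f_k(x)|>\delta\,d(x,y_k)$. The two bounds on $f_k$
force $s_k<d(x,y_k)\le s_{k-1}$, so \eqref{eq:oneterm} gives
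$|f(y_k)-f(x)|\ge\frac34\delta\,d(x,y_k)$. Replacing $y_k$ by a nearest point of
$A$ changes both sides by $o(d(x,y_k))$. Hence $\Lip(f|_A)(x)\ge3\delta/4$,
which contradicts (D3).
\end{proof}

\subsection{Smoothing at a deterministic scale}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
We may assume that $g$ vanishes at some point, so that $\E\|u\|_\infty\le C$ by
(G1). For $x\in K$ and $r>0$ put
\[
 \Phi(x,r)=\max_{y\in K}\frac{|u(y)-u(x)|}{d(x,y)+r},\qquad
 m(x,r)=\E\,\Phi(x,r).
\]
The function $m$ is continuous and nonincreasing in $r$. It tends to $0$ as
$r\to\infty$ and to $\E\,Su(x)$ as $r\to0$. The triangle inequality gives
\begin{equation}\label{eq:m}
 m(x,r)\le2m(x,2r),\qquad m(x,r)\le4m(x',r)\quad\text{if }d(x,x')\le r .
\end{equation}
Suppose that $\{x:\E\,Su(x)=\infty\}$ has measure $2\alpha>0$. Let $\Lambda$ be
a large integer, and choose $r_0>0$ so that
$E_\Lambda=\{x:m(x,r_0)>\Lambda\}$ has measure at least $\alpha$.

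\smallskip\noindent\emph{Step 1: the stopping scale.}
Define
\[
 \tau(x)=\inf\{r+d(x,x'):x'\in K,\ r\ge r_0,\ m(x',r)\le\Lambda\}.
\]
This function is $1$-Lipschitz, at least $r_0$, and not random. We claim that
\begin{equation}\label{eq:stop}
 m(x,\tau(x))\le8\Lambda\quad\text{on }K,\qquad
 m(x,\tau(x))\ge\Lambda\quad\text{on }E_\Lambda .
\end{equation}
For the first bound, take a competitor $(x',r)$ with $r+d(x,x')\le2\tau(x)$.
By \eqref{eq:m}, $m(x,\tau(x))\le8m(x',2\tau(x))\le8m(x',r)\le8\Lambda$. For the
second, continuity gives $r\ge r_0$ with $m(x,r)=\Lambda$, and then
$\tau(x)\le r$.

\smallskip\noindent\emph{Step 2: smoothing.}
Let $\{x_i\}\subset K$ be a maximal set with
$d(x_i,x_j)\ge(\tau(x_i)+\tau(x_j))/40$ for $i\ne j$. It is finite, and the balls
$B(x_i,\tau(x_i)/10)$ cover $K$. Divide the functions
$(1-5d(\cdot,x_i)/\tau(x_i))_+$ by their sum, which is at least $1/2$, to obtain
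a partition of unity $\{\psi_i\}$.

Suppose that $\psi_i$ is nonzero somewhere in $B(x,\tau(x)/2)$. Then
$x_i\in B(x,\tau(x))$ and $\tau(x_i)$ is comparable to $\tau(x)$. By doubling,
at most $C$ indices $i$ have this property, and each $\psi_i$ is
$C/\tau(x)$-Lipschitz on $B(x,\tau(x)/2)$. Put
\[
 v=\sum_iu(x_i)\psi_i,\qquad
 \beta(x)=\frac1{\tau(x)}\sup_{B(x,\tau(x))}|u-u(x)| .
\]
Then $\|v\|_\infty\le\|u\|_\infty$ and
\begin{equation}\label{eq:smooth}
\begin{aligned}
 |v(x)-u(x)|&\le\beta(x)\tau(x),\\
 |v(y)-v(x)|&\le C\beta(x)\,d(x,y)\qquad\text{if }d(x,y)<\tau(x)/2 .
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 3: choice of a sample path.}
Since $\tau$ is not random, (G1) gives $\E\,\beta(x)\le C$, and (G2) shows that
$\Phi(x,\tau(x))$ has variance at most $1$. So, for each $x$, the inequalities
\begin{equation}\label{eq:good}
 \beta(x)\le\sqrt\Lambda,\qquad
 |\Phi(x,\tau(x))-m(x,\tau(x))|\le\Lambda/2
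\end{equation}
hold with probability at least $1-C\Lambda^{-1/2}$. By Fubini's theorem and
Markov's inequality we can fix a path $u$ with $\|u\|_\infty\le C$, and a compact
set $G=G_\Lambda$ with $\mu(K\setminus G)\le C\Lambda^{-1/2}$, such that
\eqref{eq:good} holds on $G$.

For $x\in G$ we have $\Phi(x,\tau(x))\le9\Lambda$. Treating the cases
$d(x,y)<\tau(x)$ and $d(x,y)\ge\tau(x)$ separately, we get
\begin{equation}\label{eq:uv}
 |u(y)-v(x)|\le18\Lambda\,d(x,y)+2\sqrt\Lambda\,\tau(x)
 \qquad(x\in G,\ y\in K).
\end{equation}
It follows that $v|_G$ is $25\Lambda$-Lipschitz for large $\Lambda$. Indeed, if
$d(x,y)<\tau(x)/2$ we use \eqref{eq:smooth}. Otherwise $\tau(x)\le2d(x,y)$ and
$\tau(y)\le3d(x,y)$, and we combine \eqref{eq:uv} with
$|v(y)-u(y)|\le\sqrt\Lambda\,\tau(y)$.

\smallskip\noindent\emph{Step 4: the contradiction.}
Extend $(25\Lambda)^{-1}v|_G$ to a $1$-Lipschitz function $f_\Lambda$ on $K$ with
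$\|f_\Lambda\|_\infty\le C/\Lambda$. By (D1) and \eqref{eq:smooth},
$\Lip f_\Lambda\le C\Lambda^{-1/2}$ almost everywhere on $G$. Also let
$D_\Lambda=\dist(\cdot,G)$. By (D1), $\Lip D_\Lambda=0$ almost everywhere on $G$.
Moreover $\|D_\Lambda\|_\infty\to0$ as $\Lambda\to\infty$, because $\mu|_K$ has
full support. Lemma~\ref{lem:flat} shows that $Sf_\Lambda$ and $SD_\Lambda$ tend
to $0$ in measure.

Put $\eps=10^{-3}$. For all large $\Lambda$ there is therefore a point
$x\in E_\Lambda\cap G$ with $Sf_\Lambda(x)\le\eps$ and $SD_\Lambda(x)\le\eps$. By
\eqref{eq:stop} and \eqref{eq:good} there is $y\in K$ with
\[
 |u(y)-u(x)|\ge\tfrac12\Lambda R,\qquad\text{where }R=d(x,y)+\tau(x).
\]
Since $SD_\Lambda(x)\le\eps$, some $y'\in G$ satisfies $d(y,y')\le\eps R$. Then
$d(x,y')\le2R$ and $\tau(y')\le2R$. We apply \eqref{eq:uv} at $y'$, the bound on
$Sf_\Lambda(x)$, and \eqref{eq:smooth}:
\begin{align*}
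 |u(y)-u(x)|&\le|u(y)-v(y')|+|v(y')-v(x)|+|v(x)-u(x)|\\
 &\le(18\eps\Lambda+4\sqrt\Lambda)R+50\eps\Lambda R+\sqrt\Lambda\,R .
\end{align*}
For large $\Lambda$ this is less than $\Lambda R/2$, a contradiction.
\end{proof}

\subsection{Linear and metric differentials}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Let $g:X\to H$ be $1$-Lipschitz. We may assume that $H$ is separable, with
orthonormal basis $\{e_i\}$. Fix a chart $(U,\phi)$. By (D2) it suffices to
consider almost every $x\in U\cap K$, with $K$ as above. We may thus assume that
(D1) holds for $K$ at $x$, and that each $\langle g,e_i\rangle$ has a unique
differential at $x$. By Theorem~\ref{thm:width} and (G3), we may also assume
that the difference quotients of $g|_K$ at $x$ form a precompact set.

For a finite linear combination $e$ of the $e_i$, let $\lambda_e$ be the
differential of $\langle g,e\rangle$ at $x$. It is linear in $e$, and
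$\Lip(\lambda_e\circ\phi)(x)\le|e|$. So $e\mapsto\lambda_e$ is bounded, and there
is a linear map $A:\R^n\to H$ with $\lambda_e=\langle A\,\cdot\,,e\rangle$. The
vectors
\[
 \frac{g(y)-g(x)-A(\phi(y)-\phi(x))}{d(x,y)},\qquad y\in K\setminus\{x\},
\]
lie in a compact set, and each of their coordinates tends to $0$ as $y\to x$.
Hence they tend to $0$ in norm. By (D1), the same holds for $y\in X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Let $g$ be the composition of $F$ with a bilipschitz embedding of $Z$ in a
Hilbert space. Let $x$ be a point where $g$ is differentiable and (D4) holds.
In any blow-up at $x$, differentiability of $g$ gives
$\hat\varrho(y,z)\le C_x|\hat\phi(y)-\hat\phi(z)|$. Thus $\hat\varrho$ vanishes
on the fibers of $\hat\phi$.

Given $y,z\in\hat X$, take $\gamma$ as in (D4) with
$v=\hat\phi(z)-\hat\phi(y)$. The points $\gamma(1)$ and $z$ lie in one fiber, so
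\begin{equation}\label{eq:limit}
 \hat\varrho(y,z)=\hat\varrho(y,\gamma(1))=\|\hat\phi(y)-\hat\phi(z)\|_F .
\end{equation}
Suppose that \eqref{eq:full} fails for $\|\cdot\|_F$. Then there are
$y_j,z_j\to x$ for which the error is at least a fixed positive multiple of
$r_j=d(x,y_j)+d(x,z_j)>0$. Blow up along a subsequence of $r_j$ for which $y_j$
and $z_j$ converge to points of $\hat X$. These points violate
\eqref{eq:limit}.
\end{proof}

\section{Differentiability spaces built from finite metric spaces}

In this section we construct the domains for Theorems~\ref{thm:converse}
and~\ref{thm:alexandrov}. For a finite metric space $M$, let $c_2(M)$ be the
least distortion of an embedding of $M$ in Hilbert space, and let $\sep M$ be
the smallest nonzero distance in $M$. Put $I=[0,1]^3$. Constants $C$ in this
section are universal.

\begin{theorem}\label{thm:construction}
Let $M_1,M_2,\dots$ be finite metric spaces of diameter at most $1$, whose
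cardinalities are powers of two, with $c_2(M_j)>2^j$. There are indices $j(l)$
and numbers $r_l\in(0,1)$, for $l\ge1$, which satisfy
\begin{equation}\label{eq:tail}
 \sum_{l'>l}r_{l'}\le\tfrac14\,r_l\sep M_{j(l)}
\end{equation}
and have the following property. Put
\[
 \Omega=\prod_{l\ge1}M_{j(l)},\qquad
 \varrho(\omega,\omega')=\sum_{l\ge1}r_l\,d_{M_{j(l)}}(\omega_l,\omega'_l),
 \qquad X=I\times\Omega,
\]
and let $\mu$ be the product of Lebesgue measure and the uniform probability
measures. Then $X$ carries a metric $d$ such that:
\begin{enumerate}
\item $X$ is compact, $\mu$ is doubling, and $(X,d,\mu)$ is a differentiability
space with the single chart $\phi(x,\omega)=x$;
\item $\varrho(\omega,\omega')\le d((x,\omega),(y,\omega'))$ for all pairs of
points;
\item for almost every $(x,\omega)$ there are $\omega'\ne\omega$, with
$\varrho(\omega,\omega')$ arbitrarily small, such that
$d((x,\omega),(x,\omega'))\le3\varrho(\omega,\omega')$.
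\end{enumerate}
\end{theorem}

\subsection{The construction}
We first attach a pattern of scales to each $M_j$. Fix $j$, write $M=M_j$ and
$N=|M|=2^q$, and identify $M$ as a set with $\{0,1\}^q$. For a pair
$e=\{i,i'\}$ of distinct points, let $|e|$ be their distance. For a map $c$ on
$M$ with values in $\R$ or in a Hilbert space, put
$\Delta_ec=|c_i-c_{i'}|/|e|$. The next lemma is the standard dual description
of Euclidean distortion \cite{LLR}.

\begin{lemma}\label{lem:dual}
There are weights $a_e,b_e\ge0$ with $\sum_ea_e=1$ and $\sum_eb_e\le4^{-j}$ such
that $\sum_ea_e(\Delta_ec)^2\le\sum_eb_e(\Delta_ec)^2$ for all $c:M\to\R$.
\end{lemma}

\begin{proof}
The vectors $((\Delta_ec)^2)_e$, with $c$ Hilbert space valued, form a closed
convex cone. Since $c_2(M)>2^j$, it misses the cube of vectors with all entries
in $[1,4^j]$. Take a linear functional that is nonpositive on the cone and
positive on the cube. Let $a$ and $b$ be the positive and negative parts of its
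coefficients. Then $\sum a_e>4^j\sum b_e$, and it remains to normalize.
\end{proof}

Put $\pi_e=a_e+b_e$, and keep only the pairs with $\pi_e>0$. Define
$\kappa\in(0,1]$ by $\kappa\sum_e\pi_e|e|^{-3}=1$. Choose positive dyadic
rationals $v_e$ with
\begin{equation}\label{eq:slabs}
 \sum_ev_e=1,\qquad \tfrac12\kappa\pi_e\le v_e|e|^3\le2\kappa\pi_e .
\end{equation}
Cut $I$, perpendicularly to the first axis, into \emph{slabs}: one slab of width
$v_e$ and label $e$ for each $e$. Put $\delta=2^{-j-10}$. Choose powers of two
$\ell_1>\dots>\ell_q>h$ so that every $v_e$ is an integer multiple of $h$ and
\begin{equation}\label{eq:scales}
 \ell_1\le\delta^2\min_ev_e,\quad \ell_{k+1}=\delta^2\ell_k,\quad
 h\le\delta^2\ell_q,\quad (h/\ell_q)^3\le4^{-j}\kappa/N .
\end{equation}
Finally put $r=h^3$ and $\theta=\kappa N^{-1}(r/h)^3\in(0,1)$. This completes
the $j$-th pattern.

We call the factors of $\Omega$ \emph{blocks}. For $j=1,2,\dots$ in turn, assign
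the $j$-th pattern to $\lceil1/\theta\rceil$ consecutive blocks. This defines
$j(l)$, and we write $\theta_l,\delta_l,N_l$ for the parameters of block $l$.
Then $\delta_l\to0$ and
\begin{equation}\label{eq:sums}
 \sum_l\theta_l=\infty,\qquad \sum_l4^{-j(l)}\theta_l<\infty .
\end{equation}
Multiply all lengths in the pattern of block $l$ by a power of two $L_l$, and
repeat the pattern with period $L_l$ over $I$. Let $h_l$ and $r_l$ be the
rescaled values of $h$ and $r$. We take $L_1=1$ and choose inductively
\begin{equation}\label{eq:period}
 L_{l+1}\le\delta_l^2\,r_l\sep M_{j(l)} .
\end{equation}
This implies \eqref{eq:tail}. Note also that
\begin{equation}\label{eq:r}
 r_lL_l^2=h_l^3,\qquad r_l\le\delta_lh_l .
\end{equation}

Concatenating the blocks identifies $\Omega$ with $\{0,1\}^{\mathbb N}$. From
now on we number the bits consecutively, and $\ell_k$ is the rescaled length
attached to bit $k$. If bit $k$ lies in block $l$, put $t_k=\ell_k/\delta_l$.

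We join the \emph{sheets} $I\times\{\omega\}$ by two kinds of \emph{links}.
\begin{itemize}
\item Let $p$ be the center of a dyadic cube of side $\ell_k$. A \emph{bit link}
joins $(p,\omega)$ to $(p,\omega')$ whenever $\omega$ and $\omega'$ differ
exactly in bit $k$.
\item Let $P_l$ be the set of centers of dyadic cubes of side $h_l$. For
$p\in P_l$, let $e(p)$ be the label of the slab of block $l$ that contains $p$.
An \emph{exchange link} joins $(p,\omega)$ to $(p,\omega')$ whenever
$\{\omega_l,\omega'_l\}=e(p)$ and all other blocks agree.
\end{itemize}
We call $p$ the \emph{location} of the link and $\varrho(\omega,\omega')$ its
\emph{width}. The links of block $l$ have widths between $r_l\sep M_{j(l)}$ and
$r_l$. The exchange links at $p\in P_l$ have width $w_p=r_l|e(p)|$.

Let $\mathcal L$ be the set of functions $u:X\to\R$ that are continuous in the
product topology, are $1$-Lipschitz on each sheet, and change across each link
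by at most its width. Define
\[
 d(\xi,\xi')=\sup_{u\in\mathcal L}|u(\xi)-u(\xi')| .
\]
Distance functions of $I$ and of $(\Omega,\varrho)$ belong to $\mathcal L$. So
$\phi$ is $1$-Lipschitz and isometric on sheets, and assertion (2) of
Theorem~\ref{thm:construction} holds. By moving to the nearest bit link and
back, one changes bit $k$ at cost at most $3\ell_k$. Functions in $\mathcal L$
are continuous, so
\begin{equation}\label{eq:cyl}
 d((x,\omega),(x,\omega'))\le4\ell_{k+1}
 \quad\text{if $\omega,\omega'$ share their first $k\ge0$ bits.}
\end{equation}
Hence $d$ is a metric that induces the product topology, and $\mathcal L$ is its
set of $1$-Lipschitz functions.

\subsection{The shape of balls}
For $0<s<t_1$ define $k=k(s)$ by $t_{k+1}\le s<t_k$. Then
\begin{equation}\label{eq:small}
 \ell_{k(s)+1}\le2^{-10}s,\qquad \ell_{k(s)+1}=o(s)\quad\text{as }s\to0 .
\end{equation}
A \emph{cylinder} at scale $s$ is a subset of $\Omega$ obtained by prescribing
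the first $k(s)$ bits. Fix $\xi=(x,\omega)$. Call two distinct cylinders
\emph{adjacent} if they are joined by a link of width less than $s$ located in
$B_I(x,s)$. Let $\Sigma(\xi,s)$ be the union of the cylinders in the component
of this graph that contains $\omega$.

\begin{lemma}\label{lem:balls}
The set $\Sigma=\Sigma(\xi,s)$ consists of at most $36$ cylinders, and
\begin{equation}\label{eq:balls}
 B(\xi,s)\subset B_I(x,s)\times\Sigma,\qquad
 B_I(x,2s)\times\Sigma\subset B(\xi,150s).
\end{equation}
Moreover $\mu(B(\xi,s))$ is comparable to $s^32^{-k(s)}$, and $\mu$ is doubling.
\end{lemma}

\begin{proof}
Let $l$ be the block of bit $k=k(s)$. Links of later bits, and exchange links of
later blocks, do not change the cylinder.

Consider the links of earlier bits and the exchange links of earlier blocks.
They are located at centers of dyadic cubes of side at least $100t_k$, and
distinct such centers are at least $50t_k$ apart. So at most one of them lies in
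$B_I(x,s)$. A point is the center of at most one dyadic cube, and all the
lengths $\ell_{k'}$ and $h_{l'}$ are distinct. Hence these links act on
cylinders through a single involution, which either flips an earlier bit or
transposes two values of an earlier block. Together with the flip of bit $k$, it
generates a group $\Gamma$ of order at most $4$. In particular, the blocks before
$l$ take at most two joint values on $\Sigma$.

The ball $B_I(x,s)$ meets at most two slabs of block $l$, by the first condition
in \eqref{eq:scales}. So at most $2\cdot2\cdot2=8$ cylinders of $\Sigma$ contain
an end of an exchange link of block $l$ located in this ball. Every cylinder of
$\Sigma$ lies in the $\Gamma$-orbit of one of these, or of the cylinder of
$\omega$. This gives at most $36$ cylinders.

The function $(y,\omega')\mapsto(s-|y-x|)_+\mathbf 1_\Sigma(\omega')$ lies in
$\mathcal L$, since it changes only across links of width at least $s$. It
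equals $s$ at $\xi$, which proves the first inclusion. For each cylinder $A$,
the set $B_I(x,s)\times A$ has diameter at most $3s$, by \eqref{eq:cyl} and
\eqref{eq:small}. For adjacent cylinders these sets are within distance $s$ of
each other. This proves the second inclusion.

Finally, $B(\xi,s)$ contains the product of $B_I(x,s/2)$ with the cylinder of
$\omega$, which gives the estimate of the measure. Since $k(s/2)\le k(s)+1$, the
doubling inequality holds at small radii. For the remaining radii it follows
from the lower bound on the measure.
\end{proof}

\subsection{Real-valued functions collapse the exchange links}
Fix $u\in\mathcal L$. Its gradient $\nabla u$ along the sheets exists almost
everywhere, and $|\nabla u|\le1$. Let $u_l$ be the average of $u$ over all
blocks after the $l$-th. The gradients $\nabla u_l$ are conditional expectations
of $\nabla u$, so they form a martingale and
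\begin{equation}\label{eq:martingale}
 \sum_{l\ge1}\|\nabla u_l-\nabla u_{l-1}\|_{L^2(\mu)}^2\le1 .
\end{equation}
Write $f_E$ for the mean of $f$ over $E\subset I$. For $p\in P_l$ let $Q_p$ be
the dyadic cube centered at $p$, and let $B_p=B_I(p,w_p)\subset Q_p$. If
$e(p)=\{i,i'\}$ and $\eta$ is a value of the first $l-1$ blocks, put
\[
 \sigma_p(\eta)=\frac1{w_p}
 \bigl|u_l(\cdot,\eta,i)_{B_p}-u_l(\cdot,\eta,i')_{B_p}\bigr| .
\]
This is the mean slope of $u$ across the links at $p$. These links show that
$\sigma_p\le3$.

\begin{lemma}\label{lem:collapse}
With $\E_\eta$ denoting the average over $\eta$,
\[
 \sum_{l\ge1}\frac1{N_l}\,\E_\eta\sum_{p\in P_l}w_p^3\,\sigma_p(\eta)^2<\infty .
\]
\end{lemma}

\begin{proof}
Fix $l$, $\eta$, and a dyadic cube $T$ of side $L_l$. Write $j=j(l)$ and drop the
index $l$ from the parameters. Sums over $p$ run over $P_l\cap T$. Define
$V:I\to\R^M$ by $V_i(x)=u_l(x,\eta,i)-u_{l-1}(x,\eta)$, and give $\R^M$ the
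Euclidean norm. Let $c=V_T$.

We apply H\"older's inequality and the Sobolev--Poincar\'e inequality in $\R^3$,
$\|f-f_Q\|_{L^6(Q)}\le C\|\nabla f\|_{L^2(Q)}$, to each component of $V$. This
gives
\[
 w_p|V_{B_p}-V_{Q_p}|^2\le C\int_{Q_p}|\nabla V|^2 .
\]
By the Poincar\'e inequality on $T$ and \eqref{eq:r},
\[
 \sum_pw_p|V_{Q_p}-c|^2\le\frac r{h^3}\int_T|V-c|^2
 \le C\int_T|\nabla V|^2 .
\]
Put $D_e=r^{-1}\Delta_ec$ and $\chi_p=|\sigma_p-D_{e(p)}|$. Since
$\chi_p\le2|V_{B_p}-c|/w_p$, the last two estimates yield
\begin{equation}\label{eq:error}
 \mathcal E:=\sum_pw_p^3\chi_p^2\le C\int_T|\nabla V|^2 .
\end{equation}

There are $v_e(L/h)^3$ points $p$ with $e(p)=e$. Put $\Theta=N\theta L^3$. By
\eqref{eq:slabs}, the numbers $W_e=\sum_{e(p)=e}w_p^3$ satisfy
$\frac12\Theta\pi_e\le W_e\le2\Theta\pi_e$. Lemma~\ref{lem:dual} now gives
\[
 \sum_pw_p^3\sigma_p^2\le2\mathcal E+2\sum_eW_eD_e^2
 \le2\mathcal E+8\Theta\sum_eb_eD_e^2 .
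\]
We have $D_e^2\le18+2\chi_p^2$ whenever $e(p)=e$. Average this over such $p$, and
use $\sum b_e\le4^{-j}$ and $\Theta b_e\le2W_e$:
\[
 \Theta\sum_eb_eD_e^2\le18\cdot4^{-j}\Theta
 +2\sum_e\frac{\Theta b_e}{W_e}\sum_{e(p)=e}w_p^3\chi_p^2
 \le18\cdot4^{-j}\Theta+4\mathcal E .
\]
By \eqref{eq:error}, it follows that
$\sum_pw_p^3\sigma_p^2\le C\,4^{-j}N\theta L^3+C\int_T|\nabla V|^2$.

Sum over the $L^{-3}$ cubes $T$, divide by $N$, and average over $\eta$. The
$l$-th term of the series is then at most
\[
 C\,4^{-j(l)}\theta_l+C\|\nabla u_l-\nabla u_{l-1}\|_{L^2(\mu)}^2 ,
\]
which is summable by \eqref{eq:sums} and \eqref{eq:martingale}.
\end{proof}

\begin{lemma}\label{lem:generic}
For almost every $(x,\omega)$ and every $\eps>0$, the following hold for all
sufficiently large $l$.
\begin{enumerate}
\item[(a)] No bit link of block $l$ is located within $r_l/\eps$ of $x$.
\item[(b)] If $p\in P_l$, $|x-p|<w_p/\eps$ and $\omega_l\in e(p)$, then
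$\sigma_p(\omega_1,\dots,\omega_{l-1})\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat a fixed rational $\eps$. The set where (a) fails has
measure at most $C\eps^{-3}\sum_k(r_l/\ell_k)^3$, the sum being over the bits of
block $l$. By \eqref{eq:scales} this is at most $C\eps^{-3}4^{-j(l)}\theta_l$.
The set where (b) fails has measure at most $C\eps^{-5}$ times the $l$-th term
in Lemma~\ref{lem:collapse}. Both bounds are summable, and the Borel--Cantelli
lemma applies.
\end{proof}

\subsection{Differentiability of functions, and recurrence of links}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
It remains to prove that $\phi$ is a chart, and to prove (3).

Let $u\in\mathcal L$. Since $\mu$ is doubling, almost every $\xi=(x,\omega)$ is a
Lebesgue point of $\nabla u$. Fix such a point, with $x$ interior to $I$, at
which Lemma~\ref{lem:generic} holds. Put
$\tilde u(y,\omega')=u(y,\omega')-\nabla u(\xi)\cdot y$. We must show that the
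oscillation of $\tilde u$ on $B(\xi,s)$ is $o(s)$.

Let $A$ be a cylinder in $\Sigma(\xi,s)$. By Lemma~\ref{lem:balls}, the set
$B_I(x,2s)\times A$ occupies a definite fraction of $B(\xi,150s)$. So the mean of
$|\nabla\tilde u|^4$ over it tends to $0$ with $s$, uniformly in $A$. On some
sheet of $A$ the mean over $B_I(x,2s)$ is no larger. Morrey's inequality bounds
the oscillation of $\tilde u$ there by $o(s)$. With \eqref{eq:cyl} and
\eqref{eq:small}, we obtain constants $c_A$ such that
\begin{equation}\label{eq:const}
 \tilde u=c_A+o(s)\quad\text{on }B_I(x,2s)\times A,
\end{equation}
uniformly in $A$.

Fix $\eps>0$. We claim that adjacent cylinders $A,A'$ of $\Sigma(\xi,s)$ satisfy
\begin{equation}\label{eq:adjacent}
 |c_A-c_{A'}|\le\eps s+o(s).
\end{equation}
They are joined by a link of some block $l$, with width $w<s$ and location
$p\in B_I(x,s)$. If $w\le\eps s$, the claim follows from \eqref{eq:const}.

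Suppose that $w>\eps s$, so that $|x-p|<w/\eps\le r_l/\eps$. The widths in each
block are bounded below, so $l$ is large when $s$ is small. By
Lemma~\ref{lem:generic}(a), the link is then an exchange link, and $w=w_p$. By
\eqref{eq:period} and \eqref{eq:r}, for large $l$,
\[
 L_{l+1}<s<r_l/\eps<h_l/4 .
\]
Hence $k(s)$ is the last bit of block $l$. All links of the first $l$ blocks are
located in $\frac12h_l\Z^3$, so $p$ is their only location in $B_I(x,s)$. It
follows that $\Sigma(\xi,s)=A\cup A'$. In particular $\omega_l\in e(p)$, and $A$
and $A'$ both begin with $\eta=(\omega_1,\dots,\omega_{l-1})$. The means of
$\tilde u$ over $B_p\times A$ and $B_p\times A'$ differ by $w_p\sigma_p(\eta)$,
which is at most $\eps s$ by Lemma~\ref{lem:generic}(b). Since
$B_p\subset B_I(x,2s)$, this proves \eqref{eq:adjacent}.

By Lemma~\ref{lem:balls}, \eqref{eq:const} and \eqref{eq:adjacent}, the
oscillation of $\tilde u$ on $B(\xi,s)$ is at most $36\eps s+o(s)$. As $\eps$ is
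arbitrary, $u$ is differentiable at $\xi$. Restriction to the sheet through
$\xi$ shows that the differential is unique. This proves (1).

For $p\in P_l$, let $C_p\subset Q_p$ be the dyadic cube with lower corner $p$ and
side in $(w_p/4,w_p/2]$. Put
\[
 E_l=\{(x,\omega):x\in C_p\text{ and }\omega_l\in e(p)
 \text{ for some }p\in P_l\}.
\]
By \eqref{eq:slabs},
$\mu(E_l)\ge\frac2{N_l}\sum_{p\in P_l}(w_p/4)^3\ge\theta_l/64$. For a given value
of $\omega_l$, the corresponding set of $x$ is $L_l$-periodic and is a union of
dyadic cubes of side $L_{l+1}$. So, up to null sets, the events $E_l$ depend on
different blocks of $\omega$ and on disjoint groups of binary digits of $x$, and
they are independent. By \eqref{eq:sums} and the second Borel--Cantelli lemma,
almost every $(x,\omega)$ lies in infinitely many of them.

If $(x,\omega)\in E_l$, let $(p,\omega')$ be the other end of the exchange link
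at $(p,\omega)$. Then $\varrho(\omega,\omega')=w_p\le r_l$ and
$d((x,\omega),(x,\omega'))\le2|x-p|+w_p\le3w_p$. This proves (3).
\end{proof}

\section{Examples}

We now apply Theorem~\ref{thm:construction} to particular targets. In each case
it is enough to find a bilipschitz embedding $f:(\Omega,\varrho)\to Z$. Indeed,
$F(x,\omega)=f(\omega)$ is then Lipschitz by assertion (2). By assertion (3),
almost every $\xi$ is a limit of points $\xi'\ne\xi$ with $\phi(\xi')=\phi(\xi)$
for which $d_Z(F(\xi),F(\xi'))/d(\xi,\xi')$ is bounded away from zero. So
\eqref{eq:full} fails at $\xi$ for every seminorm.

Suppose that $\omega$ and $\omega'$ first differ in block $l$, and put
$w=r_l\,d_{M_{j(l)}}(\omega_l,\omega'_l)$. By \eqref{eq:tail},
$w\le\varrho(\omega,\omega')\le5w/4$. It therefore suffices to arrange that
\begin{equation}\label{eq:embed}
 w/2\le d_Z(f(\omega),f(\omega'))\le3w/2 .
\end{equation}

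\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The finite subsets of $Z$ have unbounded Euclidean distortion. Otherwise $Z$
would embed in an ultraproduct of Hilbert spaces, which is a Hilbert space.
After adding points and applying a dilation that fixes $o$, we obtain sets
$M_j\subset Z$ that contain $o$ and satisfy the hypotheses of
Theorem~\ref{thm:construction}.

For each $z\in Z$ and $r\in(0,1)$, fix a map $\Psi_{z,r}:Z\to Z$ that multiplies
distances by $r$ and sends $o$ to $z$. Put $z_0=o$ and
$z_l(\omega)=\Psi_{z_{l-1}(\omega),r_l}(\omega_l)$. Then
$d_Z(z_l,z_{l-1})\le r_l$, so $f(\omega)=\lim_lz_l(\omega)$ exists. If $\omega$
and $\omega'$ first differ in block $l$, then
$d_Z(z_l(\omega),z_l(\omega'))=w$. Now \eqref{eq:embed} follows from
\eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:banach}]
Theorem~\ref{thm:hilbert} shows that (3) implies (1), and (1) clearly implies
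(2). If (2) holds, then $Y$ admits a bilipschitz embedding in a Hilbert space, by
Theorem~\ref{thm:converse}. It is classical that (3) follows
\cite[Chapter~7]{BeLi}. Indeed, differentiating the embedding on finite
dimensional subspaces shows that they are uniformly isomorphic to Euclidean
spaces, and an ultraproduct gives a linear embedding of $Y$ in a Hilbert space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alexandrov}]
Finite binary trees have unbounded Euclidean distortion \cite{Bou}. So we can
take each $M_j$ inside a finite metric tree $T_j$ of diameter at most $1$. Start
with $r_1T_{j(1)}$. At stage $l\ge2$, consider the points of $M_{j(l-1)}$ in the
trees added at the previous stage, and attach to each of them a copy of
$r_lT_{j(l)}$, glued at one point. The completion $Z$ of the union is a compact
$\R$-tree. Each $\omega$ selects a point $z_l(\omega)$ in one tree of each stage,
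and $f=\lim_lz_l$ satisfies \eqref{eq:embed} as before.

Flat tori also have unbounded Euclidean distortion \cite{KN}. So we can instead
take each $M_j$ inside a flat torus $T_j$ of diameter at most $1$. The
$\ell_2$-product $Z=\prod_lr_lT_{j(l)}$ is compact, geodesic and nonnegatively
curved. The inclusion $\Omega\subset Z$ satisfies \eqref{eq:embed} by
\eqref{eq:tail}.
\end{proof}

\end{document}
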